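\documentclass[10pt]{amsart}
\usepackage[OT2,T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\numberwithin{equation}{subsection}
\newtheorem{Thm}[subsubsection]{Theorem}
\newtheorem{Lem}[subsubsection]{Lemma}
\newtheorem{Prop}[subsubsection]{Proposition}
\newtheorem{Cor}[subsubsection]{Corollary}
\newtheorem{mainThm}{Theorem}
\theoremstyle{definition}
\newtheorem{Def}[subsubsection]{Definition}
\newtheorem{Rem}[subsubsection]{Remark}
\newtheorem{Setup}[subsubsection]{Setup}
\newtheorem{IntroConj}{Conjecture}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\qp}{\mathbb{Q}_p}
\newcommand{\qpbr}{\breve{\mathbb{Q}}_p}
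\newcommand{\af}{\mathbb{A}_f}
\newcommand{\afp}{\mathbb{A}_f^p}
\newcommand{\abr}{\breve{\mathbb{A}}}
\newcommand{\g}{\mathsf{G}}
\newcommand{\h}{\mathsf{H}}
\newcommand{\x}{\mathsf{X}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\gx}{(\mathsf{G},\mathsf{X})}
\newcommand{\gxp}{(\mathsf{G}',\mathsf{X}')}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Gb}{\mathbf{G}_b}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\pf}{\mathrm{perf}}
\newcommand{\Sh}{\mathbf{Sh}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spd}{Spd}
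\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Igs}{Igs}
\DeclareMathOperator{\Ig}{Ig}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title{Exotic isomorphisms of Igusa stacks of abelian type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of van Hoften--Sempliner on exotic isomorphisms between the Igusa stacks of pure inner forms. The result covers Shimura data of abelian type of every Dynkin type, at every prime, with no condition on ramification. It makes their geometric Jacquet--Langlands correspondence unconditional. We also weaken their hypothesis on the center and, for extended Igusa stacks, remove the Hasse principle. The main ingredient is a Hartogs theorem: after a Weil restriction, a morphism of Igusa stacks given on the basic locus extends uniquely over the other Newton strata.
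\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview} Shimura varieties attached to inner forms of one group usually have different dimensions, and yet parts of their reductions modulo $p$ can coincide. Tian--Xiao \cite{TX} worked this out for quaternionic Shimura varieties. Xiao--Zhu \cite{XZ} proposed a general form of the phenomenon, the exotic Hecke correspondences, and constructed them for unramified data of PEL type; ramified examples are due to van den Hove \cite{vdH}. For Hilbert modular varieties, Caraiani--Tamiozzo \cite{CT} obtained isomorphisms of Igusa varieties, and Jiang \cite{Jiang} compared the Igusa stacks.

Van Hoften and Sempliner \cite{vHS} conjectured that the Igusa stacks of two pure inner forms agree over the Newton strata which they have in common, see Conjecture \ref{Conj:Main}. Their main theorem \cite[Theorem 2]{vHS} concerns groups which split over an unramified extension of $\qp$. It proves the conjecture in PEL type $A_{2n+1}$ for $p>2$. It also proves it for adjoint groups of types $B$ and $C$, conditionally on a result announced by Xiao--Zhu. We prove the whole conjecture, see Theorem \ref{Thm:Main}, by a method which does not use that result. We first record what this gives for cohomology.

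\subsection{Main cohomological results} Fix a prime $p$ and an isomorphism $\CC\simeq\overline{\Q}_p$. Groups and torsors over $\Q$ are written in sans serif, and their base changes to $\qp$ in italics.

\begin{Setup}\label{Setup}
Let $\gx$ be a Shimura datum of abelian type, let $\sP$ be a right $\g$-torsor over $\Q$ with a point $\kappa^p\in\sP(\afp)$, and put $\g'=\Aut_{\g}(\sP)$. Let $\gxp$ be a Shimura datum of abelian type satisfying \cite[Assumption 2.7.2]{vHS}: twisting by $\sP_\R$ carries the class of $\x$ in $B(\R,\g)$ to the class of $\x'$.

We use $\kappa^p$ to identify $\g(\afp)$ with $\g'(\afp)$. We use twisting by $P$ to identify $\Bun_G$ with $\Bun_{G'}$ and $B(G)$ with $B(G')$. If $\mu,\mu'$ are the Hodge cocharacters, we put
\[U=B(G,-\mu)\cap B(G',-\mu').\]
\end{Setup}

Let $\ell\ne p$, let $\Lambda\in\{\overline{\Q}_\ell,\overline{\mathbb F}_\ell\}$ and fix $\sqrt p\in\Lambda$. For sufficiently small $K^p$, let $\mathcal C=R\Gamma(\Sh_{K^p}\gx,\Lambda)[\dim\x]$ and let $n$ be the dimension of the representation $V_\mu$ of $\widehat G$. Define $\mathcal C'$ and $n'$ similarly.

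\begin{mainThm}\label{Thm:Coh}
Suppose that $\gx$ satisfies Milne's axiom SV5, that $\Sha^1(\Q,\g)$ is trivial, that $U\neq\emptyset$ and that $|\pi_0(Z(G))|\in\Lambda^\times$. Then all four conclusions of \cite[Theorem 1]{vHS} hold. In particular, for a semisimple $L$-parameter $\phi$:
\begin{enumerate}
\item If $\phi$ is supercuspidal and $n,n'\in\Lambda^\times$, then $\mathcal C_{\phi,\chi}\neq0\Leftrightarrow\mathcal C'_{\phi,\chi}\neq0$ for every character $\chi$ of the center of the Hecke algebra of level $K^p$.
\item If $P$ is trivial and $\phi$ has centralizer $Z(\widehat G)^{\Gal_{\qp}}$, then there are a complex $\mathcal N$ and Hecke equivariant isomorphisms $\mathcal C_\phi\simeq\mathcal N^{\oplus n}$ and $\mathcal C'_\phi\simeq\mathcal N^{\oplus n'}$.
\end{enumerate}
\end{mainThm}

\subsection{The conjecture} Let $\Igs^\circ\gx\to\Bun_G$ be the Igusa stack of the good reduction locus, constructed over $\mathbb F_p$ in \cite{DHKZ1,DHKZ2}. A subscript $U$ denotes the open substack lying above $U\subset|\Bun_G|$.

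\begin{IntroConj}[{\cite[Conjecture 1]{vHS}}]\label{Conj:Main}
In Setup \ref{Setup}, suppose that SV5 holds and that $\Sha^1(\Q,\g)$ is trivial. Then $\Igs^\circ\gx_U$ and $\Igs^\circ\gxp_U$ are $\g(\afp)$-equivariantly isomorphic over $\Bun_G$.
\end{IntroConj}

\subsubsection{}\label{subsub:Extended} It is suggested in \cite[Remark 1.3.5]{vHS} that the Hasse principle becomes unnecessary for extended Shimura varieties. For each class in the finite set $\Sha^1(\Q,\g)$, choose a torsor $\sQ$ representing it and a point $a_\sQ\in\sQ(\af)$. Put $\g_\sQ=\Aut_\g(\sQ)$ and $\x_\sQ=\sQ(\R)\times^{\g(\R)}\x$. This is a Shimura datum of abelian type, by the Hasse principle for $\g^\ad$. The point $a_\sQ$ identifies $\g_\sQ$ with $\g$ over $\af$, so we get a v-stack over $\Bun_G$ with an action of $\g(\afp)$,
\[\Igs^{\mathrm{ext}}\gx=\coprod_{\sQ\in\Sha^1(\Q,\g)}\Igs^\circ(\g_\sQ,\x_\sQ).\]

\subsection{Main geometric results}

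\begin{mainThm}\label{Thm:Main}
In Setup \ref{Setup}, suppose that the connected center of $\g$ splits over a CM field. Then there is a $\g(\afp)$-equivariant isomorphism
\[\Igs^{\mathrm{ext}}\gx_U\xrightarrow{\ \sim\ }\Igs^{\mathrm{ext}}\gxp_U\]
of v-stacks over $\Bun_G$. In particular, Conjecture \ref{Conj:Main} is true.
\end{mainThm}

The hypothesis on the center is Milne's axiom SV6, which follows from SV5. It also holds for the inner forms of $\Res_{\sF/\Q}\mathrm{GSp}_{2g}$ with $\sF$ totally real, so the theorem covers both cases raised in \cite[Remark 1.5.7]{vHS}. We allow $p=2$ and wildly ramified groups. We also allow $\x$ to be of type $D^\R$ while $\x'$ is of type $D^{\mathbb H}$.

\begin{mainThm}\label{Thm:Corr}
In Theorem \ref{Thm:Main}, suppose that $\Sha^1(\Q,\g)$ is trivial. Then for $[b]\in U$ the Igusa varieties of $\gx$ and $\gxp$ attached to $b$ are $\g(\afp)\times G_b(\qp)$-equivariantly isomorphic. If both data are of Hodge type, then the exotic Hecke correspondences of \cite[Conjecture 2.7.16]{vHS} exist for all parahoric levels.
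\end{mainThm}

\begin{Rem}
The conjecture is restated in \cite[Section 2.7]{vHS} without a hypothesis on the center. We do not treat centers which fail SV6. Nor do we treat the variants mentioned there for Kottwitz cocycles and for the locus of bad reduction.
\end{Rem}

\subsection{The proof of Theorem \ref{Thm:Main}} Call $\gx$ \emph{large} if every simple factor of $\g^\ad$ is a Weil restriction from a field of degree at least $3$, and if $d_b:=\langle2\rho,\nu_b\rangle\ge2$ for every non-basic $[b]\in B(G,-\mu)$. Any datum becomes large after Weil restriction from a suitable totally real field.

\begin{mainThm}\label{Thm:Extension}
In Setup \ref{Setup}, suppose that both data are large and that $U\ne\emptyset$. Work over $\overline{\mathbb F}_p$. Then every $\g(\afp)$-equivariant $\Bun_G$-morphism from the basic locus of $\Igs^\circ\gx$ to $\Igs^\circ\gxp$ extends uniquely to a $\Bun_G$-morphism on $\Igs^\circ\gx_U$. The extension is equivariant.
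\end{mainThm}

\subsubsection{} We add one Newton stratum $[b]$ at a time. By a theorem of Gleason--Ivanov--Zillinger \cite{GIZ}, the pullback of the Igusa stack to the Fargues--Scholze chart at $b$ is an open subset of the analytified Igusa variety. The strata already treated form a neighborhood of infinity in it. The Igusa variety is affine up to cusps, and largeness ensures that it has dimension at least $2$ and that the cusps have codimension at least $3$. Functions near infinity then extend, by a perfect version of Grothendieck's Lefschetz theory \cite{SGA2}.

\subsubsection{} It remains to compare the basic loci. Basic uniformization has been studied by many authors, most recently by Shen--Wu \cite{ShenWu}. We need a refinement which keeps track of the torsor $\sP$. It rests on Proposition \ref{Prop:Lambda}, a form of Milne's rationality conjecture \cite{Milne} for CM abelian varieties. A proof of that conjecture is given in the preprint \cite{OAI}. We do not use it, and deduce what we need from Kim's functoriality of Igusa stacks \cite{Kim}. Finally we undo the Weil restriction by taking Galois fixed points; this idea is due to van Hoften--Sempliner \cite[Section 6.2]{vHS}.

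\section{Preliminaries} In Sections \ref{Sub:Igusa} and \ref{Sub:Charts} we state what we use about Igusa stacks and about $\Bun_G$. In Section \ref{Sub:Auxiliary} we introduce some auxiliary Shimura data.

\subsection{Conventions} Let $k=\overline{\mathbb F}_p$ and fix a prime $\ell\neq p$. Until Section \ref{subsub:Frobenius}, all v-stacks are over $\Spd k$, and the diamonds of Shimura varieties and flag varieties are taken over $\CC_p$.

A \emph{function} on a v-stack $W$ is a section of the sheaf $(R,R^+)\mapsto R$, and $\cO(W)$ is the ring of functions. Two maps to a separated v-sheaf are equal if they agree at all geometric points of rank one. For a separated $k$-scheme $Y$, we write $Y^\diamond\subset Y^\lozenge$ for the v-sheaves of $R^+$-valued and of $R$-valued points. They depend only on the perfection $Y^\pf$.

\subsection{Igusa stacks}\label{Sub:Igusa} Let $\gx$ be of abelian type. We write $\Sh(\g)$ for the Shimura variety at infinite level, $\Sh^\circ(\g)$ for the diamond of its good reduction locus, and $\cX=\cX(\g)$ for $\Igs^\circ\gx$. We use the following results, see \cite[Theorem 1]{DHKZ2} and \cite[Section 1 and Theorem B]{Kim}.
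\begin{enumerate}[({I}1)]
\item The map $\Gr_{G,-\mu}\to\Bun_{G,-\mu}$ is a v-cover, and $\cX\times_{\Bun_G}\Gr_{G,-\mu}=\Sh^\circ(\g)$, equivariantly for $\g(\af)$. In particular, $\cX$ is a separated sheaf over $\Bun_G$.
\item A morphism of Shimura data induces a unique morphism of Igusa stacks compatible with (I1).
\item Under the canonical isomorphism between the absolute Frobenius of $\Bun_G$ over $\mathbb F_p$ and the identity, the absolute Frobenius of $\cX$ over $\mathbb F_p$ is the identity.
\end{enumerate}

\subsubsection{}\label{subsub:GoodLocus} At finite level, the good reduction locus is the quasicompact open subset whose classical points are those with vanishing monodromy operator. It is therefore compatible with inverse images under closed immersions of Shimura data and under ad-isomorphisms, that is, morphisms which induce an isomorphism of adjoint groups. It has the same connected components as the Shimura variety. In Hodge type this is the degree zero case of \cite[Corollary 4.6]{LanStroh}, and the general case follows by taking finite \'etale quotients.

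\subsubsection{}\label{subsub:Center} Let $\sZ$ be the center of $\g$ and let $\sZ(\Q)^-$ be the closure of $\sZ(\Q)$ in $\sZ(\af)$. Put $\Omega_\g=\sZ(\Q)^-/\sZ(\Q)$. By Chevalley's theorem on units, $\Omega_\g=\mathcal E\otimes(\widehat\Z/\Z)$ for any arithmetic subgroup $\mathcal E\subset\sZ(\Q)$, so it is a $\Q$-vector space. The set $\Sh(\g)(\CC)$ is the quotient of $\g(\Q)\backslash\x\times\g(\af)$ by a free action of $\Omega_\g$, see \cite[2.1.10]{DeligneCorvallis}. Hence every geometric point of $\Sh(\g)$ has stabilizer $\sZ(\Q)^-$ in $\sZ(\af)$.

\subsection{The charts of Fargues--Scholze}\label{Sub:Charts} For $b\in G(\qpbr)$ we write $M_b$ for the separated v-sheaf $\widetilde{\mathcal M}_b$ of \cite[Section V.3]{FS}. It classifies $G$-bundles with a filtration of the type opposite to a Harder--Narasimhan filtration, together with an identification of the associated graded with $\mathcal E_b$. The group $G_b(\qp)$ acts on it. We use the following properties.
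\begin{enumerate}[({M}1)]
\item The map $M_b\to\Bun_G$ is universally open, and it is a v-cover of the open substack of generalizations of $[b]$. The inverse image of the stratum $[b]$ is a closed point $o\simeq\Spd k$. See \cite[V.3.5--V.3.7]{FS}. We put $M_b^\times=M_b\setminus o$, which is empty if $b$ is basic.
\item The sheaf $M_b$ is unchanged by pure inner twisting and by ad-isomorphisms. This is clear from the definition.
\item Let $\mathcal G$ be a parahoric model of $G$. Then $M_b(R,R^+)$ classifies $\mathcal G$-shtukas with leg at $p=0$, together with an isomorphism between the induced Witt vector shtuka over $R$ and $(\mathcal G,b\sigma)$. This is \cite[Theorem 1.1]{GIZ}, since such a shtuka is a meromorphic $G$-bundle with a lattice in its generic isocrystal.
\end{enumerate}

\subsection{Auxiliary Shimura data}\label{Sub:Auxiliary}

\subsubsection{}\label{subsub:Zigzag} Let $h\in\x$. By real approximation, there are a datum $(\g_1,\x_1)$ of Hodge type, a central isogeny $\g_1^\der\to\g^\der$ and a point $h_1\in\x_1$ with $h_1^\ad=h^\ad$. Let $\g_2$ be the identity component of $\g_1\times_{\g^\ad}\g$, with the conjugacy class of $(h_1,h)$, and let $\sT=\g_2^{\mathrm{ab}}$. Then $\g_2^\der=\g_1^\der$, and we get ad-isomorphisms of Shimura data
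\begin{equation}\label{Eq:Zigzag}
\g_1\times\sT\hookleftarrow\g_2\to\g.
\end{equation}

\subsubsection{}\label{subsub:Res} Let $\sF$ be a totally real Galois extension of $\Q$ with group $\Gamma$. We give $\h=\Res_{\sF/\Q}\g_\sF$ the Shimura datum $\x_\h=\prod_{\sF\to\R}\x$. It is of abelian type, because $\h_1=\g_1\cdot\Res_{\sF/\Q}\g^\der_{1,\sF}$ is of Hodge type: if $V$ is a symplectic representation giving a Hodge embedding of $\g_1$, then $V\otimes\sF$ gives one of $\h_1$. Note that $\Omega_\h^\Gamma=\Omega_\g$.

\begin{Lem}\label{Lem:Large}
There is a finite extension $F_1/\qp$ such that $(\h,\x_\h)$ is large whenever $[\sF:\Q]\ge3$ and the completions $\sF_{\mathfrak p}$ above $p$ contain $F_1$.
\end{Lem}
\begin{proof}
Let $F_0$ be a splitting field of $G$, and let $F_1/F_0$ have degree $|\pi_1(G^\ad)|$. By Shapiro's lemma, a class $[b]\in B(H,-\mu_H)$ gives classes $b_{\mathfrak p}\in B(\sF_{\mathfrak p},G^\ad)$, and $d_b=\sum_{\mathfrak p}\langle2\rho,\nu_{b_{\mathfrak p}}\rangle$. The Kottwitz invariant of $b_{\mathfrak p}$ is the transfer of $-\mu$. This is a multiple of $[\sF_{\mathfrak p}:F_0]$ in $\pi_1(G^\ad)$, so it vanishes.

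Suppose that the dominant Newton point $\nu$ of $b_{\mathfrak p}$ is nonzero, and let $M$ be its centralizer. Then $\nu$ is the projection to the center of $M$ of an element $\sum n_\alpha\alpha^\vee$, where $n_\alpha\in\Z$ and $\alpha$ runs over the simple roots not in $M$. Each $n_\alpha$ is the pairing of $\nu$ with a fundamental weight, so $n_\alpha\ge0$. Therefore
\[\langle2\rho,\nu\rangle=\langle2\rho-2\rho_M,\nu\rangle=\sum n_\alpha\bigl(2-\langle2\rho_M,\alpha^\vee\rangle\bigr)\ge2\sum n_\alpha\ge2.\qedhere\]
\end{proof}

\section{A Hartogs theorem in perfect geometry} This section does not involve Shimura varieties. We extend functions in Section \ref{Sub:Functions}, pass to finite \'etale quotients in Section \ref{Sub:Quotients}, and extend morphisms in Section \ref{Sub:Morphisms}.

\subsection{Functions}\label{Sub:Functions}

\begin{Def}
A \emph{model} is a triple $(\overline Y,s,\partial)$, where $\overline Y$ is a connected normal projective $k$-variety of dimension at least $2$, where $s$ is a nonzero section of an ample line bundle $\cL$, and where $\partial\subset\overline Y$ is closed of codimension at least $3$ (possibly empty).

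We put $Y=\overline Y\setminus\partial$ and $D=\{s=0\}$, and define $A$ by $\Spec A=(\overline Y\setminus D)^\pf$. The \emph{domain} of the model is the open subsheaf $W=Y^\diamond\cap(\Spec A)^\lozenge$ of $(\Spec A)^\lozenge$. We let $W^\times\subset W$ be the open subsheaf on which $s$ is topologically nilpotent.
\end{Def}

Normalizing $\overline Y$ in a finite extension of its function field gives a new model. Its sheaves $W$ and $W^\times$ are the inverse images of the old ones.

\begin{Prop}\label{Prop:Hartogs}
For any model, $\cO(W^\times)=A$. In particular $W^\times$ is connected.
\end{Prop}
\begin{proof}
Since $W^\times$ only depends on $\partial\cap D$, we may assume that $\partial\subset D$. Let $\Spec B\subset Y$ be an open subset on which $\cL$ is trivial. The part of $W^\times$ in $(\Spec B)^\diamond$ is affinoid perfectoid with ring of functions $\widehat B[1/s]$, where $\widehat B$ is the $s$-adic completion of $B^\pf$. Using $s$ to embed the powers of $\cL$ in each other, we find
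\[\cO(W^\times)=\varinjlim_m\varprojlim_nH^0(Y^\pf,\cL^m/\cL^{-n}).\]
By normality, $\varinjlim_mH^0(Y^\pf,\cL^m)=A$ and $H^0(Y^\pf,\cL^{-n})=0$ for $n>0$. It thus suffices to show that for $n>0$ the following map is zero:
\begin{equation}\label{Eq:Transition}
s:H^1(Y^\pf,\cL^{-n-1})\to H^1(Y^\pf,\cL^{-n}).
\end{equation}

Let $j:Y\to\overline Y$ be the inclusion. As $Y$ is normal and $\partial$ has codimension at least $3$, the sheaf $R^1j_*\cO_Y$ is coherent by \cite[VIII, Corollaire 2.3]{SGA2}. It is supported on $D$, so it is killed by some $s^c$. Consider the exact sequence
\[0\to H^1(\overline Y,\cL^{-m})\to H^1(Y,\cL^{-m})\to H^0(\overline Y,R^1j_*\cO_Y\otimes\cL^{-m}).\]
The first group vanishes for $m\gg0$ by the lemma of Enriques--Severi--Zariski. Hence $s^c:H^1(Y,\cL^{-m-c})\to H^1(Y,\cL^{-m})$ is zero for $m\gg0$. Now \eqref{Eq:Transition} is the colimit over $e$ of the maps $s^{p^e}:H^1(Y,\cL^{-(n+1)p^e})\to H^1(Y,\cL^{-np^e})$, and these vanish for $e\gg0$.
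\end{proof}

\begin{Lem}\label{Lem:Gauss}
Let $W$ be the domain of a model, let $C/k$ be an algebraically closed perfectoid field, and let $\widetilde W\to W_C=W\times\Spd C$ be a torsor under a profinite group. Let $\widetilde W^\times$ be the inverse image of $W^\times$. If a function on $\widetilde W\setminus\widetilde W^\times$ vanishes at all points lying in the closure of $|\widetilde W^\times|$, then it is zero.
\end{Lem}
\begin{proof}
The rank one points of $W_C\setminus W_C^\times$ lie in the affinoid perfectoid spaces $T=(\Spec B)^\diamond\times\Spd C$, where $\Spec B\subset Y\setminus D$ is open. The spectral norm of $\cO(T)=B^\pf\widehat\otimes_kC$ is multiplicative, because $B$ is geometrically integral. Let $\xi\in T$ be the corresponding Gauss point. Composing it with the valuation attached to a component of $D$ gives a specialization $\xi'\in W_C$. At $\xi'$ we have $|\varpi|<|s|<1$ for a pseudouniformizer $\varpi\in C$.

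View $\xi'$ as a point of the adic generic fiber of the formal completion of $Y\otimes\cO_C$. A quasicompact open neighborhood of $\xi'$ meets $\{|\varpi|\le|s|<1\}$ in a nonempty constructible set. Such a set contains a classical point by \cite[Section 4]{Huber}, and this point lies in $W^\times_C$. So $\xi'$ is in the closure of $|W_C^\times|$.

The map $\widetilde W\to W_C$ is open, so our function vanishes at all points above $\xi'$, and hence at all points above $\xi$. On a finite \'etale cover of $T$, the spectral norm of a function is attained above $\xi$, as one sees from its characteristic polynomial. The same then holds on the profinite cover. Thus the function vanishes above every $T$.
\end{proof}

Together, these two results show that $\cO(W)=\cO(W^\times)=A$.

\subsection{Quotients}\label{Sub:Quotients}

\begin{Def}
A \emph{Hartogs domain} is a small v-sheaf $W$ with an open subsheaf $W^\times$, for which there exist a model $(\overline Y_1,s_1,\partial_1)$ and a finite \'etale surjection $W_1\to W$ from its domain, such that $W_1^\times$ is the inverse image of $W^\times$.

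A $\Z_\ell$-local system on $W$ is \emph{admissible} if, for some such model, its pullback to $W_1$ comes from a local system on $Y_1$ which is ramified along every trait in $\overline Y_1$ with generic point in $Y_1$ and closed point in $\partial_1$.
\end{Def}

\begin{Lem}\label{Lem:Quotient}
Let $W_1\to W$ be as above, and put $A=\cO(W)\subset A_1=\cO(W_1)$.
\begin{enumerate}
\item The ring $A$ is a normal domain, $A_1$ is integral over $A$, and $\cO(W^\times)=A$.
\item The map $W\to(\Spec A)^\lozenge$ is an open immersion, and the inverse image of $W$ in $(\Spec A_1)^\lozenge$ is $W_1$.
\item A rank one point $z$ of $W$ lies outside $W^\times$ if and only if $|a(z)|\le1$ for all $a\in A$.
\end{enumerate}
\end{Lem}
\begin{proof}
Let $n$ be the degree of $W_1\to W$. Each $a\in A_1$ has a characteristic polynomial $P_a\in A[t]$, so $A_1$ is integral over $A$. Moreover $a\in A$ if and only if $a$ is constant on geometric fibers, that is, if and only if $P_a=(t-a)^n$ in $A_1[t]$. This identity can be checked on $W_1^\times$, which gives $\cO(W^\times)=A$. It can also be checked after multiplying $a$ by a nonzero element of $A$. So $A=A_1\cap\operatorname{Frac}A$ is normal.

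Let $z\in W(C,C^+)$ be a geometric point with fiber $z_1,\dots,z_n$, and let $\psi:A_1\to C$ extend the evaluation at $z$. For each $a\in A_1$ we have $\psi(a)=a(z_i)$ for some $i$. A $k$-vector space is not a finite union of proper subspaces, so $\psi$ is the evaluation at one of the $z_i$. Thus
\[W_1\times_WW_1\to W_1\times_{(\Spec A)^\lozenge}(\Spec A_1)^\lozenge\]
is bijective on geometric points. Both sides are qcqs over $W_1$, so it is an isomorphism by \cite[Lemma 12.5]{Scholze}. Since $(\Spec A_1)^\lozenge\to(\Spec A)^\lozenge$ is a v-cover, (2) follows. Part (3) is clear for $W_1$, and follows for $W$ by integrality.
\end{proof}

\subsection{Morphisms}\label{Sub:Morphisms}

\begin{Prop}\label{Prop:Maps}
Let $W,W'$ be Hartogs domains with admissible local systems $\LL,\LL'$. Let $g_0:W^\times\to W'$ be a morphism with $g_0^*\LL'\simeq\LL|_{W^\times}$. Then $g_0$ extends uniquely to a morphism $g:W\to W'$, and $g$ maps $W\setminus W^\times$ into $W'\setminus W'^\times$.
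\end{Prop}
\begin{proof}
By Lemma \ref{Lem:Quotient}, the map $g_0$ gives a homomorphism $A'\to A$, and hence a unique extension $g:W\to(\Spec A')^\lozenge$. We must show that $g$ sends every geometric point $z$ into the open subsheaf $W'$. The last assertion then follows from Lemma \ref{Lem:Quotient}(3).

We first reduce to models. Choose models for $W$ and $W'$ which witness admissibility, with rings $A_1$ and $A_1'$. Lift $z$ to $W_1$, and then to an irreducible component of $\Spec(A_1\otimes_{A'}A_1')$. This component dominates $\Spec A_1$, since an integral extension of domains with normal base satisfies going down after any base change. Normalize $\overline Y_1$ in its function field. In this way we may assume that $W$ and $W'$ are domains of models, that $\LL$ and $\LL'$ live on $Y$ and $Y'$, and that $g$ comes from a morphism $u:\Spec A\to\Spec A'$. After a Frobenius twist, $u$ is a morphism of varieties.

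Let $O\subset Y\setminus D$ be the open subset where $u$ avoids $\partial'$. Then $W^\times\subset O^\lozenge$. A connected finite \'etale cover of $O$ stays connected on $W^\times$, by Proposition \ref{Prop:Hartogs} for the normalization of $\overline Y$ in that cover. So pullback of local systems from $O$ to $W^\times$ is fully faithful, and $u^*\LL'\simeq\LL$ on $O$.

Let $T\subset Y\times\overline Y'$ be the closure of the graph of $u|_O$. If $T$ met $Y\times\partial'$, there would be a trait in $T$ with generic point in the graph and closed point in $Y\times\partial'$. Along it $\LL$ would be unramified and $\LL'$ ramified, which is impossible. Thus $T\subset Y\times Y'$. For $z\in W(C,C^+)$, the point $(z,u(z))\in T(C)$ extends to $T(C^+)$ because $T\to Y$ is proper. Hence $u(z)\in W'(C,C^+)$.
\end{proof}

\section{Extension from the basic locus} In Sections \ref{Sub:Statement}--\ref{Sub:Abelian} we show that the Igusa stack becomes a union of Hartogs domains on each chart $M_b$. We deduce Theorem \ref{Thm:Extension} in Section \ref{Sub:Extension}.

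\subsection{The Igusa stack on a chart}\label{Sub:Statement} Let $\gx$ be of abelian type and let $[b]\in B(G,-\mu)$. Put
\[\cZ=\cZ_b(\g)=M_b\times_{\Bun_G}\cX,\qquad\cZ^\times=M_b^\times\times_{\Bun_G}\cX.\]
The group $\Gb=\g(\afp)\times G_b(\qp)$ acts on $\cZ$ by changing trivializations. By (I1), v-locally on $M_b$ the sheaf $\cZ$ is a base change of $\Sh^\circ(\g)\to\Gr_{G,-\mu}$, compatibly with the action of $\g(\afp)\times\sZ(\qp)$.

A \emph{level} is a subgroup $K=K^p\times K_Z\times J$ of $\Gb$, where $K^p\subset\g(\afp)$ is compact, open and neat, where $K_Z\subset\sZ(\qp)$ is compact open, and where $J$ is a torsion free compact open subgroup of $\{g\in G^{\mathrm{sc}}(\qpbr):b\sigma(g)b^{-1}=g\}$. Levels are stable under conjugation and form a basis of neighborhoods of $1$. We put
\[\overline K=K/(K\cap\sZ(\Q)^-),\qquad\cZ_K=[\cZ/\overline K].\]
A $K$-stable lattice in $\operatorname{Lie}\g^\ad\otimes\Q_\ell$ defines a local system $\LL_K$ on $\cZ_K$.

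\begin{Thm}\label{Thm:Charts}
Let $K$ be a level.
\begin{enumerate}
\item If $b$ is basic, then $\cZ_K$ is a disjoint union of copies of $\Spd k$.
\item If $\gx$ is large and $b$ is not basic, then $(\cZ_K,\cZ_K^\times)$ is a disjoint union of Hartogs domains, on each of which $\LL_K$ is admissible.
\end{enumerate}
In particular, in both cases $\overline K$ acts freely and $\cZ=\varprojlim_K\cZ_K$.
\end{Thm}

\subsection{The Hodge type case}\label{Sub:Hodge} We prove the theorem when $\gx$ is of Hodge type and $K$ is small enough.

\subsubsection{} Choose a Hodge embedding in $\mathrm{GSp}(V)$, a self-dual lattice and a stabilizer Bruhat--Tits model as in \cite[Section 3.1]{vHS}. Let $\mathcal G$ be the identity component of that model. Let $S$ be the perfect special fiber over $k$ of the integral model of level $K^p\mathcal G(\Z_p)$. It is finite \'etale over the special fiber at stabilizer level. It is perfectly finite over a Siegel variety $\mathscr A_g$ with neat level prime to $p$, and we write $\cA$ for the abelian scheme on $S$. By \cite[Theorem VII]{DHKZ1}, the pullback of $\cX/K^p$ to the stack of $\mathcal G$-shtukas bounded by $\mu$ with leg at $p=0$ is $S^\diamond$.

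By \cite{He}, we may choose $b$ in its class so that $(\mathcal G,b\sigma)$ is bounded by $\mu$. Let $\mathbb X_b$ be the corresponding polarized $p$-divisible group. Let $\Ig\to S$ classify isomorphisms between the Witt vector shtuka on $S$ and $(\mathcal G,b\sigma)$. It is a torsor under $G_b(\qp)\cap\mathcal G(\breve\Z_p)$ over the central leaf $C_b\subset S$, which is locally closed of pure dimension $d_b$; see \cite{HamacherKim}, \cite[Section 4.3]{DHKZ1} and \cite[Theorem 6.4.1]{vHS}. The leaf is perfectly smooth, since its completions at closed points are all isomorphic by \cite{PR}. Put $\Ig_K=\Ig/(K_Z\times J)$. Then (M3) gives
\begin{equation}\label{Eq:Chart}
\cZ_K=S^\diamond\times_{S^\lozenge}\Ig_K^\lozenge.
\end{equation}
If $b$ is basic then $d_b=0$, and we are done. Assume from now on that we are in case (2). We will use the following standard fact.

\begin{Lem}\label{Lem:Leaf}
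Let $w\in S$ specialize to $x$, and suppose that $\cA_w[p^\infty]$ and $\cA_x[p^\infty]$ are geometrically isomorphic to $\mathbb X_b$, ignoring polarizations. If one of $w,x$ lies in $C_b$, then so does the other.
\end{Lem}
\begin{proof}
The two Newton points are comparable and have the same image in $\mathrm{GL}(V)$, so they are equal. Realize the specialization by a valuation ring with algebraically closed fraction field. The $G$-isocrystal over it is constant, by \cite[Theorem I.2.1]{FS}. So the shtuka is given by a point of the Witt vector affine flag variety of $\mathcal G$. At the generic point the associated lattice in $V\otimes\qpbr$ is isomorphic to the Dieudonn\'e module of $\mathbb X_b$, so it is defined over $k$. The map to the affine Grassmannian of $\mathrm{GL}(V)$ has finite fibers. Hence our point is constant.
\end{proof}

\subsubsection{} We now change the $p$-divisible group by an isogeny, as in the proof of the affineness of leaves in \cite{CS}. Let $\mathbb X'$ be the minimal principally polarized $p$-divisible group isogenous to $\mathbb X_b$. By \cite{OortFoliations,OortMinimal}, its leaf $C'\subset\mathscr A_g$ is an Ekedahl--Oort stratum and is closed in its Newton stratum. Fix a quasi-isogeny from $\mathbb X_b$ to $\mathbb X'$ respecting the polarizations. For small $K$ it gives an abelian scheme $\cA'$ on $\Ig_K$ which is isogenous to $\cA$, and a map $\Ig_K\to C'$. This map is perfectly finite. Indeed, Lemma \ref{Lem:Leaf} shows that $C_b$ is closed in the inverse image of the Siegel leaf of $\mathbb X_b$. So $\Ig$ is integral over the Siegel Igusa variety, which is integral over $C'$.

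Fix a connected component of $\Ig_K$. Take the closure of its image in the minimal compactification $\mathscr A_g^*$, and let $\overline Y$ be the normalization of this closure in the finite separable extension defined by the component. Let $\partial\subset\overline Y$ be the inverse image of the boundary. The component is the perfection of the inverse image of $C'$ in $\overline Y$.

\begin{Lem}\label{Lem:Cusps}
We have $\dim\partial\le d_b-3$ if $\partial$ is nonempty.
\end{Lem}
\begin{proof}
Choose a discrete valuation of $k(\overline Y)$ centered at a generic point of $\partial$, and let $C$ be the completed algebraic closure. We get a point $x\in\Ig_K(C)$ above a generic point $\eta$ of $C_b$. The abelian varieties $\cA_x$ and $\cA'_x$ have bad reduction. Let $\cB$ and $\cB'$ be the abelian parts of their Raynaud extensions over $\cO_C$. The center of the valuation in $\mathscr A_g^*$ is the moduli point of the special fiber of $\cB'$. So it suffices to show that $\cB'_C$ is defined over an algebraically closed field $k_1$ of transcendence degree at most $d_b-3$ over $k$.

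By \cite[Chapter III]{FaltingsChai} we have
\begin{equation}\label{Eq:Raynaud}
\cA_x[p^\infty]\simeq\mu_{p^\infty}^t\times\cB_C[p^\infty]\times(\qp/\Z_p)^t,
\end{equation}
and similarly for $\cA'$. Hence $\cB_C[p^\infty]$ and $\cB'_C[p^\infty]$ are defined over $k$. If $\cB_C$ is defined over $k_1$, then so is every homomorphism $\cB_C[p^\infty]\to\cB'_C[p^\infty]$, and so is the isogenous abelian variety $\cB'_C$. It is therefore enough to treat $\cB_C$.

By Lemma \ref{Lem:Leaf}, the point $\eta$ has no proper generalization with geometrically isomorphic $p$-divisible group. This remains true at stabilizer level, where we now work. The point $x$ extends to an $\cO_C$-point of a toroidal compactification. Let $y$ be the image of the closed point, and let $R$ be the completed local ring of the special fiber at $y$. By \cite[Theorem 4.1.5]{Madapusi}, $R$ is also the completed local ring at $y$ of a torus embedding of a torus torsor $\Xi\to\mathscr C$. The abelian part of the degeneration over $R$ is pulled back from $\mathscr C$. The relative dimension $r$ of $\Xi\to\mathscr C$ is the dimension of the center of the unipotent radical of a proper rational parabolic subgroup of $\g$. Since $\gx$ is large, $r\ge3$.

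Let $c\in\mathscr C$ be the image of $x$. Let $T$ be the closure of the fiber $\Xi_c$ in the torus embedding. Among the primes of $R$ minimal over the ideal of $T$, choose one, $\mathfrak w$, which specializes to the image of $x$. It lies over the generic point of $\Xi_c$. By the analog of \eqref{Eq:Raynaud}, the $p$-divisible groups at $\mathfrak w$ and at $x$ are geometrically isomorphic. So $\mathfrak w$ maps to $\eta$ in the Shimura variety. Writing $e=\dim\overline{\{y\}}$, we obtain
\[\operatorname{trdeg}_kk(c)+r-e=\dim R/\mathfrak w\le d_b-e.\]
We may thus take for $k_1$ the algebraic closure of $k(c)$ in $C$.
\end{proof}

\subsubsection{} By \cite[Theorem 4.5.4]{Boxer}, a power of the Hodge bundle has a section on the closure of $C'$ in $\mathscr A_g$ whose nonvanishing locus is $C'$. Its pullback $s$ to $Y=\overline Y\setminus\partial$ extends to $\overline Y$ by Lemma \ref{Lem:Cusps}. The Hodge bundle is ample on $\overline Y$ and $d_b\ge2$, so $(\overline Y,s,\partial)$ is a model.

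Good reduction over a valuation ring is invariant under isogeny. So \eqref{Eq:Chart} says that $\cZ_K$ is the disjoint union of the domains $W$ of these models. A rank one point of $W$ gives an $\cO_C$-point of $S$, and its image in $|\Bun_G|$ is the class of the isocrystal at the closed point, see \cite[Section 2.4]{vHS}. This class is $[b]$ exactly when the Newton polygon of $\cA'$ is constant over $\cO_C$, that is, when the closed point maps to $C'$. Hence $W\cap\cZ_K^\times=W^\times$.

Finally, the Tate module of $\cA'$ gives a homomorphism $\pi_1(Y)\to\g(\Q_\ell)$, from which $\LL_K$ arises. Along a trait meeting $\partial$ only at its closed point, $\cA'$ does not have potentially good reduction. The image of inertia then contains a nontrivial unipotent element, which acts nontrivially on $\operatorname{Lie}\g^\ad$. So $\LL_K$ is admissible.

\subsection{The abelian type case}\label{Sub:Abelian} The next lemma is a variant of the results of \cite[Section 6.4]{vHS}.

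\begin{Lem}\label{Lem:Devissage}
Let $\varphi:(\g_2,\x_2)\to\gx$ be an ad-isomorphism of data of abelian type, and suppose that $b=\varphi(b_2)$ with $[b_2]\in B(G_2,-\mu_2)$. Put $\cZ_2=\cZ_{b_2}(\g_2)$. Let $K_2$ and $K$ be levels with the same factor $J$ and with $\varphi(K_2)\subset K$.
\begin{enumerate}
\item The map $\cZ_{2,K_2}\to\cZ_K$ is finite \'etale.
\item If $\varphi$ is injective and $K_2$ is small, then it is an open and closed immersion for a suitable $K$.
\item Every geometric point of $\cZ$ is a $\Gb$-translate of a point coming from $\cZ_2$.
\end{enumerate}
\end{Lem}
\begin{proof}
Choose a torsion free compact open subgroup $J'\subset G^{\mathrm{sc}}(\qp)$. The map of sheaf quotients
\[\Sh^\circ(\g_2)/K_2^pK_{2,Z}\to\Sh^\circ(\g)/K^pK_Z\]
is a map of $J'$-torsors over the map between the good reduction loci of levels $K_2^pK_{2,Z}J'$ and $K^pK_ZJ'$. It is therefore finite \'etale. In case (2) it is an open and closed immersion for suitable $K^p$ and $K_Z$, by \cite[Proposition 1.15]{DeligneTravaux}. The two data have the same flag variety and the same chart $M_b$. So, v-locally on $M_b$, the map $\cZ_2/K_2^pK_{2,Z}\to\cZ/K^pK_Z$ is a base change of the map above. Dividing by $J$ gives (1) and (2).

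The group $\g(\af)$ is transitive on $\pi_0(\Sh(\g))$, and $G(\qp)$ acts trivially on $\cX$. So after a translation by $\g(\afp)$, the image in $\cX$ of a given point of $\cZ$ lifts to $\cX(\g_2)$. The filtration lifts to the $G_2$-bundle, as it is a reduction to a parabolic subgroup. Its associated graded is isomorphic to $\mathcal E_{b_2}$, and a choice of isomorphism gives a point of $\cZ_2$. The image of this point differs from ours by an element of $G_b(\qp)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Charts}]
Call $\cZ_K$ \emph{good} if it is covered by finite \'etale maps from domains of models, compatibly with the open subsheaves $(-)^\times$ and in such a way that the pullback of $\LL_K$ is admissible. In the basic case, use $\Spd k$ instead of domains. Goodness passes from a level to any larger level.

By Section \ref{Sub:Hodge}, it holds for the group $\g_1$ in \eqref{Eq:Zigzag}. It holds for $\g_1\times\sT$, because $\cZ(\sT)$ is the profinite set $\sT(\Q)^-\backslash\sT(\af)$ by the construction in \cite{DHKZ2}. It holds for $\g_2$ by Lemma \ref{Lem:Devissage}(2). It holds for $\g$ by parts (1) and (3) of that lemma, applied to the conjugates of $K$.

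A good $\cZ_K$ has finite stabilizers. These are trivial, since $J$ is torsion free and the image of $K^pK_Z$ in $\overline K$ acts freely on $\Sh(\g)$. So $\cZ_K$ is a sheaf. The images of the covering maps are open, closed and connected, and the theorem follows.
\end{proof}

\subsection{The proof of Theorem \ref{Thm:Extension}}\label{Sub:Extension}

\begin{Lem}\label{Lem:Identity}
Suppose that $\gx$ is large and that $b$ is not basic. Let $M'\to M_b$ be a universally open map of small v-sheaves. Then a function on $M'\times_{M_b}\cZ$ which vanishes on $M'\times_{M_b}\cZ^\times$ is zero.
\end{Lem}
\begin{proof}
The projection to $\cZ$ is open. So the function vanishes at every point whose image lies in the closure of $|\cZ^\times|$. Let $\Spd C\to M'$ be a rank one geometric point above $o$. The fiber over it is $(\cZ\setminus\cZ^\times)\times\Spd C$. The function vanishes on this fiber by Lemma \ref{Lem:Gauss}, applied to the torsors $(\cZ\times_{\cZ_K}W_1)\times\Spd C$ for the domains $W_1$ of models covering $\cZ_K$.
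\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Extension}]
Write $\cX'$ and $\cZ'$ for the objects attached to $\gxp$. Let $U_1\subset U$ be open, let $[b]$ be a non-basic closed point of $U_1$, and put $U_0=U_1\setminus\{[b]\}$. Since $U$ is finite, it suffices to extend an equivariant $\Bun_G$-morphism $f_0:\cX_{U_0}\to\cX'$ uniquely and equivariantly to $\cX_{U_1}$.

By Theorem \ref{Thm:Charts} and Lemma \ref{Lem:Quotient}(2), functions separate the geometric points of $\cZ'$. So Lemma \ref{Lem:Identity} has the following consequence.
\begin{itemize}
\item[$(*)$] If $M'\to M_b$ is universally open, then two maps $M'\times_{M_b}\cZ\to\cZ'$ which agree on $M'\times_{M_b}\cZ^\times$ are equal.
\end{itemize}

The map $f_0$ induces a $\Gb$-equivariant map $g_0:\cZ^\times\to\cZ'$ over $M_b$. For each level we get a map $\cZ_K^\times\to\cZ'_K$ which pulls $\LL'_K$ back to $\LL_K$. Each Hartogs domain $W\subset\cZ_K$ has connected $W^\times$, which therefore maps into a single Hartogs domain of $\cZ_K'$. Proposition \ref{Prop:Maps} gives unique extensions $\cZ_K\to\cZ'_K$, and in the limit an extension $g:\cZ\to\cZ'$ of $g_0$.

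The map $g$ commutes with the projections to $M_b$. This is known on $\cZ^\times$. On the complement of $\cZ^\times$ both maps to $M_b$ are constant with value $o$, by the last assertion of Proposition \ref{Prop:Maps}. As $M_b$ is separated, they are equal.

Apply $(*)$ to $M'=M_b\times_{\Bun_G}M_b$. The two pullbacks of $g$ agree above $U_0$, where both come from $f_0$. So they agree, and $g$ descends to the image of $M_b$ in $\Bun_G$. It glues with $f_0$ to a morphism on $\cX_{U_1}$. Uniqueness follows from $(*)$ with $M'=M_b$, and equivariance follows from uniqueness.
\end{proof}

\subsubsection{} For basic $b$, Theorem \ref{Thm:Charts} shows that $\cZ_b(\g)$ is a locally profinite set, the basic Igusa variety, on which $\Gb$ has open orbits. The basic locus of $\cX$ is $[\cZ_b(\g)/G_b(\qp)]$.

\begin{Cor}\label{Cor:Transitive}
If $\gx$ is large and $b$ is basic, then $\Gb$ has at most one orbit on $\cZ_b(\g)$.
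\end{Cor}
\begin{proof}
An orbit defines a nonzero $\g(\afp)$-invariant idempotent function on the basic locus. The induction above applies to invariant functions, with Lemma \ref{Lem:Quotient}(1) in place of Proposition \ref{Prop:Maps} and Lemma \ref{Lem:Identity} in place of $(*)$. So the function extends to an invariant idempotent on $\cX$. Its pullback to $\Sh^\circ(\g)$ is $\g(\af)$-invariant. By Section \ref{subsub:GoodLocus}, the group $\g(\af)$ is transitive on $\pi_0(\Sh^\circ(\g))$, so the idempotent is $1$.
\end{proof}

\section{The basic locus} In this section we compute the stabilizer of a special point of the basic Igusa variety. It is given by an inner form of $\g$. What matters is that one torsor, constructed in Section \ref{Sub:Rational}, produces these inner forms for all Shimura data at once.

\subsection{Special points}\label{Sub:Special} Let $\sL\subset\CC$ be a CM field which is Galois over $\Q$. Let $c\in\Gal(\sL/\Q)$ be complex conjugation and let $D_p$ be the decomposition group at our place above $p$. Put $\sR=\Res_{\sL/\Q}\mathbb G_m$. Let $\mu_0$ be the cocharacter given by the inclusion $\sL\subset\CC$, and let $(\sR,h_0)$ be the corresponding Shimura datum. We view a character $\chi$ of $\sR$ as the function $\tau\mapsto\langle\tau\chi,\mu_0\rangle$ on $\Gal(\sL/\Q)$.

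Fix $b_0\in\sR(\qpbr)$ representing the element of $B(R,-\mu_0)$, and fix a point $x_0\in\cZ_{b_0}(\sR)$. Let $\sR_0\subset\sR$ be the smallest $\Q$-subgroup through which $\mu_0+c\mu_0$ and $\nu_{b_0}$ factor. The torus $\overline\sR=\sR/\sR_0$ is anisotropic over $\R$ and has character group
\[N=\Bigl\{\chi:\ \chi(c\tau)=-\chi(\tau)\ \text{ and }\ \sum_{d\in D_p}\chi(d\tau)=0\ \text{ for all }\tau\Bigr\}.\]

\subsubsection{} A morphism $r:(\sR,h_0)\to\gx$ is \emph{basic} if $b=r(b_0)$ is basic. In that case $r(\sR_0)$ is central, so $\overline\sR$ acts on $\g$ by conjugation, and by (I2) the point $x_0$ maps to a point $x_r\in\cZ_b(\g)$. We call $r$ \emph{liftable} if there is a datum $(\g_1,\x_1)$ as in Section \ref{subsub:Zigzag} and a morphism $r_1:(\sR,h_0)\to(\g_1,\x_1)$ with $r_1^\ad=r^\ad$. Then $(r_1,r)$ factors through $\g_2$. Both properties are preserved by composition with $\g\to\Res_{\sF/\Q}\g_\sF$.

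\begin{Lem}\label{Lem:SpecialExists}
If the connected center of $\g$ splits over a CM field, then a basic liftable $r$ exists for all sufficiently large $\sL$.
\end{Lem}
\begin{proof}
By weak approximation for the variety of maximal tori, there is a maximal torus of $\g$ which is elliptic at $p$ and through which some $h\in\x$ factors. Choose $h_1$ as in Section \ref{subsub:Zigzag}. It factors through the corresponding maximal torus of $\g_1$. Modulo the center these tori are anisotropic over $\R$, so both split over a CM field $\sL$. The cocharacters $\mu_h$ and $\mu_{h_1}$ then define $r$ and $r_1$. The Newton point is central because the torus is elliptic at $p$.
\end{proof}

\subsubsection{} Put $\abr=\afp\times\qpbr$. Let $V$ be a representation of $\sR$ on which $h_0$ has type $\{(-1,0),(0,-1)\}$. It is polarizable, so $x_0$ maps to a $k$-point of a Siegel Igusa variety. This is an abelian variety $\cA_V$ over $k$ up to isogeny, together with an identification of its prime-to-$p$ Tate module and its covariant isocrystal with $V\otimes\abr$, the Frobenius being $b_0\sigma$. These data are additive and functorial in $V$, since they are obtained by reduction from the CM abelian varieties attached to one point of $\Sh(\sR)$. We view $\End^0(\cA_V)$ as a subalgebra of $\End(V)\otimes\abr$.

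Suppose that $r$ is basic and that $\g\subset\mathrm{GSp}(V)$ is a Hodge embedding. Then $\cZ_b(\g)$ injects into the Siegel Igusa variety by (I1), and so
\begin{equation}\label{Eq:HodgeStabilizer}
\operatorname{Stab}(x_r)=\Gb\cap\End^0(\cA_V)^\times.
\end{equation}

\subsection{A rational structure}\label{Sub:Rational} A CM type is a character $\Phi$ with values in $\{0,1\}$ and with $\Phi+c\Phi=1$. It makes $\sL$ into a representation of $\sR$, and we write $\cA_\Phi$ for the resulting abelian variety with $\sL$-action. By the Shimura--Taniyama formula and Tate's theorem \cite{Tate}, the space $\Hom^0_\sL(\cA_\Phi,\cA_{\Phi'})$ is an $\sL$-line if $\Phi'-\Phi\in N$, and it is zero otherwise. In the first case a generator acts on realizations by a unit of $\sL\otimes\abr$, which defines a class
\[\lambda(\Phi,\Phi')\in(\sL\otimes\abr)^\times/\sL^\times.\]
These classes are $\Gal(\sL/\Q)$-equivariant, and $\lambda(\Phi,\Phi'')=\lambda(\Phi,\Phi')\lambda(\Phi',\Phi'')$.

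\begin{Prop}\label{Prop:Lambda}
There is a unique homomorphism $\lambda:N\to(\sL\otimes\abr)^\times/\sL^\times$ such that $\lambda(\Phi,\Phi')=\lambda(\Phi'-\Phi)$. It is $\Gal(\sL/\Q)$-equivariant.
\end{Prop}
\begin{proof}
Call $\chi\in N$ \emph{small} if it takes values in $\{0,\pm1\}$, or equivalently if it is a difference of two CM types.

\emph{Step 1.} Let $\chi\neq0$ be small, and suppose that $\Phi_j$ and $\Phi_j+\chi$ are CM types for $j=1,2$. We show that $\lambda(\Phi_1,\Phi_1+\chi)=\lambda(\Phi_2,\Phi_2+\chi)$.

Choose a totally real $a\in\sL$ such that $\tau(a)$ has sign $(-1)^{\chi(\tau)}$ for all $\tau$. Let $\g$ be the group of unitary similitudes, with multiplier in $\mathbb G_m$, of the Hermitian form $\langle1,a\rangle$ on $\sL^2$. The maps $r_j=\operatorname{diag}(\Phi_j,\Phi_j+\chi)$ define two Shimura data of Hodge type for $\g$. They are basic and $r_1^\ad=r_2^\ad$. By (I2), the points $x_{r_1}$ and $x_{r_2}$ have the same image $x$ in the basic Igusa variety of $\g^\ad$.

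Let $\mathsf I_j$ be the special unitary group of $\End^0_\sL(\cA_{\Phi_j}\times\cA_{\Phi_j+\chi})\simeq M_2(\sL)$ for the Rosati involution. The subgroup $\mathsf I_j(\af)\subset\g^\der(\abr)$ consists of the elements commuting with Frobenius, so it does not depend on $j$. Let $\Pi$ be its image in $\g^\ad(\abr)$. The stabilizer of $x$ in $\Pi$ is discrete by Theorem \ref{Thm:Charts}. By \eqref{Eq:HodgeStabilizer} it contains the images of $\mathsf I_1(\Q)$ and $\mathsf I_2(\Q)$. Both images are cocompact in $\Pi$, so they are commensurable.

The first column of an element of $\mathsf I_j(\Q)$ has the form $(u,v\lambda_j)$, where $u,v\in\sL$ and $\lambda_j$ represents $\lambda(\Phi_j,\Phi_j+\chi)$. A subgroup of finite index in $\mathsf I_1(\Q)$ is Zariski dense. So some element of $\mathsf I_1(\Q)$ with $uv\neq0$ is a scalar multiple of an element of $\mathsf I_2(\Q)$. Comparing the ratios of the entries in the first columns gives $\lambda_1\in\lambda_2\sL^\times$.

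\emph{Step 2.} Thus $\lambda(\chi)$ is well defined for small $\chi$. Suppose that $\chi_1$, $\chi_2$ and $\chi_1+\chi_2$ are small. For each $\tau$, the three numbers $0$, $\chi_1(\tau)$, $\chi_1(\tau)+\chi_2(\tau)$ lie in $\{0,1\}$ or in $\{-1,0\}$. Hence there is a $\Phi$ such that $\Phi$, $\Phi+\chi_1$ and $\Phi+\chi_1+\chi_2$ are CM types. It follows that $\lambda(\chi_1+\chi_2)=\lambda(\chi_1)\lambda(\chi_2)$.

\emph{Step 3.} Let $e_\tau$ be the function which is $1$ at $\tau$, is $-1$ at $c\tau$ and is $0$ elsewhere. If $c\in D_p$, then $N$ has a basis consisting of elements $e_\tau$. If $c\notin D_p$, then it has a basis consisting of the $e_{d\tau}-e_\tau$, where $1\ne d\in D_p$ and $\tau$ runs over representatives of $\langle c,D_p\rangle\backslash\Gal(\sL/\Q)$. Let $\lambda'$ be the homomorphism which agrees with $\lambda$ on this basis. By Step 2 it agrees with $\lambda$ on all $e_\tau$ in the first case, and on all $e_{d\tau}-e_\tau$ in the second. Every small element is a sum of such elements with disjoint supports. So $\lambda'=\lambda$ on small elements, again by Step 2. Uniqueness and equivariance hold because the small elements generate $N$.
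\end{proof}

\subsubsection{} For a representation $V$ of $\overline\sR$, with weight spaces $V_{\sL,\chi}\subset V\otimes\sL$, put
\[V^\natural=\Bigl(\bigoplus_{\chi\in N}\lambda(\chi)V_{\sL,\chi}\Bigr)^{\Gal(\sL/\Q)}\subset V\otimes\abr.\]
This is a $\Q$-structure on $V\otimes\abr$, and $V\mapsto V^\natural$ is a fiber functor by Proposition \ref{Prop:Lambda}. It is thus given by twisting with an $\overline\sR$-torsor which has a distinguished $\abr$-point. For an affine $\Q$-scheme $\mathsf Y$ with an action of $\overline\sR$, we write $\mathsf Y^\natural$ for its twist by this torsor. Then $\mathsf Y^\natural(\abr)=\mathsf Y(\abr)$.

\begin{Prop}\label{Prop:Twist}
Let $\mathsf Y$ be as above.
\begin{enumerate}
\item We have $\mathsf Y^\natural(\af)=\mathsf Y(\afp)\times\{y\in\mathsf Y(\qpbr):b_0\cdot\sigma(y)=y\}$.
\item The real scheme $\mathsf Y^\natural_\R$ is the twist of $\mathsf Y_\R$ by the cocycle $\mu_0(-1)\in\overline\sR(\CC)$.
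\item For $V$ of type $\{(-1,0),(0,-1)\}$, we have $\End^0(\cA_V)=(\End(V)^{\sR_0})^\natural$.
\end{enumerate}
\end{Prop}
\begin{proof}
Isogenies commute with Frobenius. So the $p$-component $\lambda_p$ of a representative of $\lambda(\chi)$ satisfies $\chi(b_0)\sigma(\lambda_p)=\lambda_p$, which gives (1). For (3), note that
\[\End^0(\cA_V)\otimes\sL=\End^0_\sL(\cA_{V\otimes\sL})=\bigoplus_{\Phi'-\Phi\in N}\lambda(\Phi'-\Phi)\Hom_\sL(V_{\sL,\Phi},V_{\sL,\Phi'}).\]
For (2), let $\epsilon\in H^1(\R,\overline\sR)=\overline\sR(\R)[2]$ be the class of the torsor. Let $\chi\ne0$ be small, and use the notation of Step 1 above. By (3) we have $(\g^\der)^\natural=\mathsf I_1$, and this group is compact over $\R$. At the place given by $\sL\subset\CC$ it is the special unitary group of $\langle1,a\chi(\epsilon)\rangle$. Hence $\chi(\epsilon)=(-1)^{\chi(1)}=\chi(\mu_0(-1))$. The small elements generate $N$, so $\epsilon=\mu_0(-1)$.
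\end{proof}

\subsection{Stabilizers} If $r$ is basic, then Proposition \ref{Prop:Twist} shows that $\Gb=\g^\natural(\af)$ and that $\g^{\ad,\natural}(\R)$ is compact.

\begin{Thm}\label{Thm:Stabilizer}
If $r:(\sR,h_0)\to\gx$ is basic and liftable, then the stabilizer of $x_r$ in $\g^\natural(\af)$ is $\g^\natural(\Q)\sZ(\Q)^-$.
\end{Thm}
\begin{proof}
Let $\Delta$ be the stabilizer and put $\Delta_0=\g^\natural(\Q)\sZ(\Q)^-$. A Hodge embedding of $\g_1$ lands in $\End(V)^{\sR_0}$. So $\g_1^\natural(\Q)$ fixes $x_{r_1}$, by \eqref{Eq:HodgeStabilizer} and Proposition \ref{Prop:Twist}(3). The basic Igusa variety of $\g_2$ injects into that of $\g_1\times\sT$. By \eqref{Eq:Zigzag}, it follows that the image of $\g_1^{\der,\natural}(\Q)$ fixes $x_r$. In the same way, for $\h$ as in Section \ref{subsub:Res}, the image of $\g_1^{\der,\natural}(\sF)$ fixes the point $x_r\in\cZ_b(\g)\subset\cZ_b(\h)$.

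Let $g\in\g^\natural(\af)$, and suppose that its image in the adjoint group is rational. The fiber of $\g_1^{\der,\natural}\to\g^{\ad,\natural}$ above this image is a finite $\Q$-scheme. All its complex points are real, because both groups are compact over $\R$. So there is a totally real Galois field $\sF$ such that $g=\gamma z$, with $\gamma$ in the image of $\g_1^{\der,\natural}(\sF)$ and $z\in\sZ(\sF\otimes\af)$. By Section \ref{subsub:Center}, applied to $\h$, we get
\[g\in\Delta\iff z\in\sZ(\sF)^-\iff g\in\g^\natural(\sF)\sZ(\sF)^-\iff g\in\Delta_0.\]
The last equivalence holds because $g$ is $\Gamma$-invariant and $\Omega_\h^\Gamma=\Omega_\g$. In particular $\Delta_0\subset\Delta$.

It remains to show that every $g\in\Delta$ has rational image in the adjoint group. For a level $K$, we have $\Delta\cap K\subset\sZ(\Q)^-$ by Theorem \ref{Thm:Charts}, and $\Delta_0\backslash\g^\natural(\af)/K$ is finite. So $\Delta_0$ has finite index in $\Delta$. Thus $g$ conjugates a Zariski dense subgroup $\Delta_1\subset\g^{\ad,\natural}(\Q)$ into $\g^{\ad,\natural}(\Q)$. The equations $u\delta u^{-1}=g\delta g^{-1}$ for $\delta\in\Delta_1$ define a nonempty $\Q$-subscheme of $\g^{\ad,\natural}$. It is a torsor under the centralizer of $\Delta_1$, which is trivial. So it is a rational point, and this point is the image of $g$.
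\end{proof}

\section{Proofs of the main theorems}

\subsection{Fixed points} Let $\sF$, $\Gamma$ and $\h$ be as in Section \ref{subsub:Res}. The group $\Gamma$ acts on $(\h,\x_\h)$ and fixes $\g$. By (I2) it therefore acts on the sheaf
\[\mathcal J=\cX(\h)\times_{\Bun_H}\Bun_{G,-\mu}\]
over $\Bun_{G,-\mu}$, commuting with $\g(\afp)$. The following is a variant of \cite[Theorem 6.2.1]{vHS}.

\begin{Prop}\label{Prop:Fixed}
If every class in $\Sha^1(\Q,\g)$ becomes trivial over $\sF$, then there is a $\g(\afp)$-equivariant isomorphism $\Igs^{\mathrm{ext}}\gx\simeq\mathcal J^\Gamma$ over $\Bun_G$.
\end{Prop}
\begin{proof}
For each $\sQ$ as in Section \ref{subsub:Extended}, choose $q\in\sQ(\sF)$ and write $a_\sQ=qg$ with $g\in\h(\af)$. The point $q$ gives an embedding of Shimura data $\g_\sQ\to\h$. Following it by the translation by $g$ gives a $\g(\af)$-equivariant closed immersion $\Sh(\g_\sQ)\to\Sh(\h)$. It likewise gives a map $\cX(\g_\sQ)\to\mathcal J$, where $g_p$ identifies the two maps $\Bun_G\to\Bun_H$. By (I1) and Section \ref{subsub:GoodLocus}, it suffices to show that the $\Sh(\g_\sQ)$ are disjoint in $\Sh(\h)$ and that their union is the fixed locus of $\Gamma$. These schemes are integral over varieties, so this can be checked on $\CC$-points.

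The set $\h(\Q)\backslash\x_\h\times\h(\af)$ classifies triples consisting of a trivial $\g_\sF$-torsor $\mathsf E$, a point of $\mathsf E(\sF\otimes\af)$, and a point of $\mathsf E(\sF\otimes\R)\times^{\h(\R)}\x_\h$. Such triples have no automorphisms. By Galois descent, the fixed points of $\Gamma$ are the analogous triples over $\Q$ whose torsor is split by $\sF$. Such a torsor is trivial over $\af$, and it is trivial over $\R$ because $\sF$ is totally real. So the set of fixed points is
\[\coprod_{\sQ\in\Sha^1(\Q,\g)}\g_\sQ(\Q)\backslash\x_\sQ\times\sQ(\af).\]
Finally, $\Sh(\h)(\CC)$ is the quotient by a free action of the $\Q$-vector space $\Omega_\h$. Since $H^1(\Gamma,\Omega_\h)=0$, its fixed points form the quotient of the set above by $\Omega_\h^\Gamma=\Omega_\g$. This quotient is $\coprod_\sQ\Sh(\g_\sQ)(\CC)$.
\end{proof}

\subsection{The proof of Theorem \ref{Thm:Main}} We may assume that $U\neq\emptyset$. Then $B(G,-\mu)$ and $B(G',-\mu')$ have the same basic element. By Lemma \ref{Lem:SpecialExists}, we can choose $\sL$ and basic liftable morphisms $r:\sR\to\g$ and $r':\sR\to\g'$. Put $b=r(b_0)$ and $b'=r'(b_0)$, and take $\mu=r\mu_0$ and $\mu'=r'\mu_0$.

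\subsubsection{} We first twist $\sP$. Since $[b]=[b']$ under twisting by $P$, there is a point $\kappa_p\in\sP(\qpbr)$ with
\begin{equation}\label{Eq:AtP}
b'\sigma(\kappa_p)b^{-1}=\kappa_p.
\end{equation}
In particular $\nu_b=\nu_{b'}$ in the common center of $\g$ and $\g'$.

The class of $\x$ in $B(\R,\g)$ is represented by the cocycle of the Weil group $\CC^\times\sqcup\CC^\times j$ which is the central cocharacter $\mu+c\mu$ on $\CC^\times$ and sends $j$ to $\mu(-1)$. The assumption in Setup \ref{Setup} therefore says that $\mu+c\mu=\mu'+c\mu'$, and that there is a point $\kappa_\infty\in\sP(\CC)$ with
\begin{equation}\label{Eq:AtInfinity}
\mu'(-1)\,\overline{\kappa_\infty}\,\mu(-1)^{-1}=\kappa_\infty.
\end{equation}

It follows that $r$ and $r'$ restrict to the same central homomorphism on $\sR_0$. So the formula $t\cdot y=r'(t)\,y\,r(t)^{-1}$ defines an action of $\overline\sR$ on $\sP$. The twist $\sP^\natural$ is a $(\g'^\natural,\g^\natural)$-bitorsor. By Proposition \ref{Prop:Twist}, equation \eqref{Eq:AtP} says that $\kappa=(\kappa^p,\kappa_p)$ lies in $\sP^\natural(\af)$, and \eqref{Eq:AtInfinity} says that $\sP^\natural(\R)\neq\emptyset$.

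\subsubsection{} A smooth geometrically connected $\Q$-variety with a real point has a point over a totally real field, see \cite{MoretBailly}. Using this and Lemma \ref{Lem:Large}, we choose a totally real Galois field $\sF$ such that:
\begin{itemize}
\item the data for $\h=\Res_{\sF/\Q}\g_\sF$ and $\h'=\Res_{\sF/\Q}\g'_\sF$ are large;
\item all classes in $\Sha^1(\Q,\g)$ and in $\Sha^1(\Q,\g')$ become trivial over $\sF$;
\item there is a point $y\in\sP^\natural(\sF)$.
\end{itemize}
The groups $\h$ and $\h'$ are related by the torsor $\Res_{\sF/\Q}\sP_\sF$ as in Setup \ref{Setup}. The point $\kappa_p$ identifies $\mathcal E_b$ with $\mathcal E_{b'}$. The resulting isomorphism $\theta:\h^\natural(\af)\to\h'^\natural(\af)$ is given by $\kappa u=\theta(u)\kappa$.

By Corollary \ref{Cor:Transitive} and Theorem \ref{Thm:Stabilizer}, the points $x_r$ and $x_{r'}$ give identifications
\[\cZ_b(\h)=\g^\natural(\sF)\sZ(\sF)^-\backslash\h^\natural(\af),\qquad\cZ_{b'}(\h')=\g'^\natural(\sF)\sZ(\sF)^-\backslash\h'^\natural(\af).\]
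Send the class of $u$ to the class of the element $u'$ defined by $yu=u'\kappa$. This is a well defined $\theta$-equivariant homeomorphism, and it does not depend on the choice of $y$. Since $x_r$, $x_{r'}$ and $\kappa$ are fixed by $\Gamma$, it commutes with $\Gamma$.

Dividing by $H_b(\qp)$, we get an isomorphism between the basic loci of $\cX(\h)$ and $\cX(\h')$ over $\Bun_H$ which commutes with $\h(\afp)$ and with $\Gamma$. Apply Theorem \ref{Thm:Extension} to it and to its inverse. By uniqueness, we obtain an isomorphism
\[\cX(\h)_{U_H}\xrightarrow{\ \sim\ }\cX(\h')_{U_H},\qquad U_H=B(H,-\mu_H)\cap B(H',-\mu'_H),\]
which again commutes with $\h(\afp)$ and with $\Gamma$. The set $U$ maps into $U_H$. Pull back to the open substack of $\Bun_G$ given by $U$ and take fixed points under $\Gamma$. Proposition \ref{Prop:Fixed} then gives the isomorphism $f$ of the theorem over $k$.

\subsubsection{}\label{subsub:Frobenius} It remains to descend $f$ to $\mathbb F_p$. Like any morphism of v-stacks, $f$ commutes with the absolute Frobenius. By (I3), it therefore commutes with the Frobenius of $k$. The Igusa stacks are separated over $\Bun_G$, and the Frobenius generates a dense subgroup of $\Gal(k/\mathbb F_p)$. So $f$ commutes with the whole Galois group, and it descends.

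Finally, if $\Sha^1(\Q,\g)$ is trivial then so is $\Sha^1(\Q,\g')$, since its cardinality depends only on the center of the dual group \cite[Section 4]{Kottwitz}. This gives Conjecture \ref{Conj:Main}. \qed

\subsection{The proofs of Theorems \ref{Thm:Coh} and \ref{Thm:Corr}} Theorem \ref{Thm:Coh} is \cite[Theorem 1]{vHS}, whose one conditional hypothesis is Conjecture \ref{Conj:Main}. The first part of Theorem \ref{Thm:Corr} follows from Theorem \ref{Thm:Main} by taking fibers over $b$, and reductions in the case of the perfect Igusa varieties. The second part is deduced in \cite[Section 2.7.15]{vHS} from Conjecture \ref{Conj:Main} and the integral fiber product diagrams of the two Shimura varieties. In Hodge type these diagrams are \cite[Theorem VII]{DHKZ1}. \qed

\end{document}
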